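\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}

\DeclareMathOperator{\divergence}{div}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Ricci}{Ric}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\II}{II}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title[Sharp Sobolev inequalities on convex boundaries]{Sharp Sobolev inequalities on convex boundaries of four-manifolds with non-negative Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
On a compact four-manifold with non-negative Ricci curvature and boundary principal curvatures at least $1$, we prove that the boundary satisfies all the sharp Sobolev inequalities of the unit three-sphere, including the critical and logarithmic ones. We deduce that its intrinsic diameter is at most $\pi$ and that its area is at most $2\pi^2$, as conjectured by X.~Wang. Each bound is attained only by the Euclidean unit ball.
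\end{abstract}

\maketitle

\section{Introduction and main results}\label{Sec1}

Let $(M,g)$ be a smooth, compact, connected Riemannian manifold of dimension $n\ge3$ with non-empty boundary $\Sigma$ and outward unit normal $\nu$. The second fundamental form of $\Sigma$ is $\II(X,Y):=g(\nabla_X\nu,Y)$, and the mean curvature $H$ is its trace. We consider the conditions
\begin{equation}\label{Sec1Eq1}
\Ricci\ge0\quad\text{in }M\qquad\text{and}\qquad\II\ge g\quad\text{on }\Sigma,
\end{equation}
which are equalities for the Euclidean unit ball. We write $\nabla_\Sigma$ and $\Delta_\Sigma:=\divergence_\Sigma\nabla_\Sigma$ for the gradient and Laplacian of the induced metric, $d\sigma$ for its volume element and $|\Sigma|$ for the area of $\Sigma$. We set $d\mu:=|\Sigma|^{-1}d\sigma$ and denote the norm of $L^q(\Sigma,\mu)$ by $\|\cdot\|_q$.

\medskip
If the sectional curvature of $g$ is non-negative and $\II\ge g$, then the Gauss equation shows that $\Sigma$ has sectional curvature at least $1$, and the classical comparison theorems apply to $\Sigma$. Under \eqref{Sec1Eq1} alone, the Gauss equation gives no lower bound even on the scalar curvature of $\Sigma$. Nevertheless, Xia~\cite{Xia} proved that the first non-zero eigenvalue of $-\Delta_\Sigma$ is at least that of the unit sphere. This raises the question of whether the nonlinear comparison theorems survive as well, namely the sharp Sobolev inequalities of Ilias~\cite{Ili} and Bidaut-V\'eron and V\'eron~\cite{BidVer}, the diameter bound of Myers and the volume bound of Bishop. The last of these was conjectured by Wang~\cite[Conjecture~2]{Wang}. We show that all three hold when $n=4$.

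\begin{theorem}\label{Th1}
Assume that $n=4$ and that $(M,g)$ satisfies \eqref{Sec1Eq1}. Then for every $u\in C^\infty(\Sigma)$ and every $q\in[1,6]$, $q\ne2$,
\begin{equation}\label{Th1Eq1}
\frac{\|u\|_q^2-\|u\|_2^2}{q-2}\le\frac13\int_\Sigma|\nabla_\Sigma u|^2d\mu,
\end{equation}
and, if $u\not\equiv0$,
\begin{equation}\label{Th1Eq2}
\int_\Sigma u^2\ln\frac{u^2}{\|u\|_2^2}\,d\mu\le\frac23\int_\Sigma|\nabla_\Sigma u|^2d\mu.
\end{equation}
If a non-constant function gives equality in \eqref{Th1Eq1} with the critical exponent $q=6$, then $(M,g)$ is isometric to the Euclidean unit ball.
\end{theorem}

These are the sharp inequalities of the unit three-sphere (see Aubin~\cite{Aub} and Beckner~\cite{Bec}), so none of the constants can be lowered. Their geometric consequences are as follows.

\begin{theorem}\label{Th2}
Assume that $n=4$ and that $(M,g)$ satisfies \eqref{Sec1Eq1}. Then
$$\diam(\Sigma)\le\pi,\qquad|\Sigma|\le2\pi^2\qquad\text{and}\qquad\Vol(M)\le\frac{\pi^2}{2},$$
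where the diameter is measured with the intrinsic distance of $\Sigma$. Equality in any one of these holds if and only if $(M,g)$ is isometric to the Euclidean unit ball.
\end{theorem}

\smallskip
The proof rests on an integral identity of the kind introduced by Obata~\cite{Oba} and developed in~\cite{BidVer,GidSpr}. Since we have no control on the curvature of $\Sigma$, we apply it in the interior. Given a function $u$ on $\Sigma$, we take a positive harmonic function $U$ in $M$ such that
\begin{equation}\label{Sec1Eq2}
\partial_\nu U+U=tu^2U\quad\text{on }\Sigma,
\end{equation}
where $t>0$ is a principal eigenvalue. The function $w:=-\frac12\ln U$ satisfies
\begin{equation}\label{Sec1Eq3}
\frac12\Delta|\nabla w|^2=|E|^2+\Ricci(\nabla w,\nabla w)+\frac{4(4-n)}{n}|\nabla w|^4,
\end{equation}
where $\Delta:=\divergence\nabla$ and $E$ is the trace-free part of $\nabla^2w+2\,dw\otimes dw$. When $n=4$, this is the identity behind Colding's monotonicity formulas~\cite{Col}, and its right-hand side is non-negative. We compute the boundary term as in Reilly's formula~\cite{Rei}. The point of \eqref{Sec1Eq2} is that $U$ then enters this term only through quantities of the right sign. After discarding them, we are left with
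$$t\int_\Sigma\left(4|\nabla_\Sigma u|^2+3u^2\right)d\mu\ge t^3\int_\Sigma u^6d\mu+2,$$
which gives the critical inequality whatever the value of $t$. The other exponents follow by applying the critical inequality to a suitable affine function of $u$. For the diameter, we use the test functions of Bakry and Ledoux~\cite{BakLed}, who showed that the sharp critical Sobolev inequality implies Myers' bound. The last term of \eqref{Sec1Eq3} is negative when $n\ge5$, and we make no claim in those dimensions.

\smallskip
Several other problems have been studied under the conditions \eqref{Sec1Eq1}. Wang~\cite{Wang} proved his area conjecture for $n=3$ by combining Xia's estimate with Hersch's inequality. For general $n$, he showed that it would follow from a conjectural uniqueness theorem for positive harmonic functions, by way of a sharp Sobolev trace inequality. Partial results on that uniqueness problem are due to Guo, Hang and Wang~\cite{GuoHangWang} and Cai~\cite{Cai}. However, the trace inequality implies Escobar's conjecture~\cite{Esc} on the first Steklov eigenvalue. This was proved for non-negative sectional curvature by Xia and Xiong~\cite{XiaXio}, but it fails under \eqref{Sec1Eq1}, as shown by Sun, Wang and Wang~\cite{SunWangWang} and Girouard and H\'eli\`ere~\cite{GirHel} (see also Jiang and Sun~\cite{JiaSun}). Theorem~\ref{Th1} replaces the trace inequality by an intrinsic one. Kolesnikov and Milman~\cite{KolMil} obtained Poincar\'e-type inequalities on $\Sigma$ by applying Reilly's formula to the solution of a Neumann problem, an argument of which \eqref{Sec1Eq2} gives a nonlinear counterpart. They also obtained logarithmic Sobolev inequalities when the intrinsic curvature of $\Sigma$ is bounded from below. More recently, Yan and Zhu~\cite{YanZhu} proved that complete manifolds satisfying \eqref{Sec1Eq1} are compact.

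\section{Extended version and proofs of Theorems~\ref{Th1} and~\ref{Th2}}\label{Sec2}

We prove the critical inequality in a wider setting, which also covers convex boundaries in positive Ricci curvature.

\begin{theorem}\label{Th3}
Let $\kappa,c\ge0$ be such that $\kappa+c^2=1$. Assume that $n=4$, $\Ricci\ge3\kappa g$ in $M$ and $\II\ge cg$ on $\Sigma$, and set
$$\cA:=\left(c^3+\frac32\kappa c\right)|\Sigma|+\frac32\kappa^2\Vol(M).$$
Then for every $u\in C^\infty(\Sigma)$,
\begin{equation}\label{Th3Eq1}
\cA^{2/3}\left(\int_\Sigma u^6d\sigma\right)^{1/3}\le\int_\Sigma\left(\frac43|\nabla_\Sigma u|^2+u^2\right)d\sigma.
\end{equation}
\end{theorem}

For the geodesic ball with $\II=cg$ in the simply connected space form of curvature $\kappa$, the boundary is the unit three-sphere and $\cA=2\pi^2$. Thus \eqref{Th3Eq1} is sharp for all $\kappa$. When $\kappa=1$, one cannot replace $\cA$ by $|\Sigma|$, since the resulting eigenvalue bound is false by the examples of Li and Zhao~\cite{LiZhao}.

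\smallskip
Theorem~\ref{Th3} and the equality cases both come from the following identity.

\begin{proposition}\label{Pr1}
Under the assumptions of Theorem~\ref{Th3}, let $u\in C^\infty(\Sigma)$, $u\not\equiv0$. Then there exist $t>0$ and a positive function $U\in C^\infty(M)$ such that
\begin{equation}\label{Pr1Eq1}
\Delta U=2\kappa U\quad\text{in }M\qquad\text{and}\qquad\partial_\nu U+cU=tu^2U\quad\text{on }\Sigma.
\end{equation}
Setting
$$w:=-\frac12\ln U\qquad\text{and}\qquad E:=\nabla^2w+2\,dw\otimes dw-\left(|\nabla w|^2-\frac\kappa4\right)g,$$
we have
\begin{equation}\label{Pr1Eq2}
t\int_\Sigma\left(4|\nabla_\Sigma u|^2+3u^2\right)d\sigma-t^3\int_\Sigma u^6d\sigma-2\cA=4\cR,
\end{equation}
where
\begin{align}\label{Pr1Eq3}
\cR&:=\int_M\left(|E|^2+(\Ricci-3\kappa g)(\nabla w,\nabla w)\right)dv_g+t\int_\Sigma|\nabla_\Sigma u+u\nabla_\Sigma w|^2d\sigma\nonumber\\
&\qquad+\int_\Sigma\left((\II-cg)(\nabla_\Sigma w,\nabla_\Sigma w)+(H-3c)(\partial_\nu w)^2\right)d\sigma.
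\end{align}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{Th3}]
We may assume that $u\not\equiv0$. Each term in \eqref{Pr1Eq3} is non-negative. By \eqref{Pr1Eq2} and the inequality of arithmetic and geometric means,
$$t\int_\Sigma\left(4|\nabla_\Sigma u|^2+3u^2\right)d\sigma\ge t^3\int_\Sigma u^6d\sigma+\cA+\cA\ge3t\,\cA^{2/3}\left(\int_\Sigma u^6d\sigma\right)^{1/3}.$$
Dividing by $3t$ gives \eqref{Th3Eq1}.
\end{proof}

All our rigidity statements will be reduced to the equality case of the following result (see also \cite[Section~4]{Wang}).

\begin{theorem}[Xia~\cite{Xia}]\label{ThXia}
If $(M,g)$ satisfies \eqref{Sec1Eq1}, then the first non-zero eigenvalue $\lambda_1(\Sigma)$ of $-\Delta_\Sigma$ is at least $n-1$, with equality if and only if $(M,g)$ is isometric to the Euclidean unit ball.
\end{theorem}

We also need three standard formulas. For $w\in C^\infty(M)$, Bochner's formula reads
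\begin{equation}\label{Sec2Eq1}
\frac12\Delta|\nabla w|^2=|\nabla^2w|^2+\langle\nabla\Delta w,\nabla w\rangle+\Ricci(\nabla w,\nabla w).
\end{equation}
Along $\Sigma$, for every vector $X$ tangent to $\Sigma$, we have
\begin{align}
\nabla^2w(\nu,\nu)&=\Delta w-\Delta_\Sigma w-H\partial_\nu w,\label{Sec2Eq2}\\
\nabla^2w(X,\nu)&=\langle\nabla_\Sigma\partial_\nu w,X\rangle-\II(\nabla_\Sigma w,X).\label{Sec2Eq3}
\end{align}

\begin{proof}[Proof of Proposition~\ref{Pr1}]
Define
$$t:=\inf\left\{\int_M\left(|\nabla U|^2+2\kappa U^2\right)dv_g+c\int_\Sigma U^2d\sigma:\ U\in H^1(M),\ \int_\Sigma u^2U^2d\sigma=1\right\}.$$
Since $\kappa$ and $c$ are non-negative and not both zero, the quadratic form being minimized is coercive on $H^1(M)$. The trace map $H^1(M)\to L^2(\Sigma)$ is compact. Hence $t>0$ and there is a non-negative minimizer $U$. It solves \eqref{Pr1Eq1} and is smooth up to the boundary. The strong maximum principle gives $U>0$ in the interior. At a zero of $U$ on $\Sigma$, we would have $\partial_\nu U=0$ by \eqref{Pr1Eq1}, contrary to Hopf's lemma. So $U>0$ in $M$.

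In terms of $w$, $z:=tu^2$ and $\chi:=\partial_\nu w$, the problem \eqref{Pr1Eq1} becomes
\begin{equation}\label{Pr1Eq4}
\Delta w=2|\nabla w|^2-\kappa\quad\text{in }M\qquad\text{and}\qquad\chi=\frac{c-z}{2}\quad\text{on }\Sigma.
\end{equation}
The trace of $\nabla^2w+2\,dw\otimes dw$ is therefore $4|\nabla w|^2-\kappa$. As $n=4$, the tensor $E$ is its trace-free part, so that
\begin{align*}
|E|^2&=\left|\nabla^2w+2\,dw\otimes dw\right|^2-4\left(|\nabla w|^2-\frac\kappa4\right)^2\\
&=|\nabla^2w|^2+4\nabla^2w(\nabla w,\nabla w)+2\kappa|\nabla w|^2-\frac{\kappa^2}{4}.
\end{align*}
By \eqref{Pr1Eq4}, we have $\langle\nabla\Delta w,\nabla w\rangle=4\nabla^2w(\nabla w,\nabla w)$. Thus \eqref{Sec2Eq1} gives
$$\frac12\Delta|\nabla w|^2=|E|^2+(\Ricci-3\kappa g)(\nabla w,\nabla w)+\kappa|\nabla w|^2+\frac{\kappa^2}{4}.$$
Substituting $|\nabla w|^2=\frac12(\Delta w+\kappa)$ in the third term and integrating, we find
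\begin{multline}\label{Pr1Eq5}
\int_\Sigma\left(\nabla^2w(\nabla w,\nu)-\frac\kappa2\chi\right)d\sigma\\
=\int_M\left(|E|^2+(\Ricci-3\kappa g)(\nabla w,\nabla w)\right)dv_g+\frac34\kappa^2\Vol(M).
\end{multline}

On $\Sigma$, we have $\nabla w=\nabla_\Sigma w+\chi\nu$. By \eqref{Sec2Eq2}, \eqref{Sec2Eq3} and \eqref{Pr1Eq4},
\begin{multline*}
\nabla^2w(\nabla w,\nu)=\chi\left(2\chi^2+2|\nabla_\Sigma w|^2-\kappa-\Delta_\Sigma w-H\chi\right)\\
+\langle\nabla_\Sigma\chi,\nabla_\Sigma w\rangle-\II(\nabla_\Sigma w,\nabla_\Sigma w).
\end{multline*}
After an integration by parts on $\Sigma$, the left-hand side of \eqref{Pr1Eq5} equals
\begin{multline}\label{Pr1Eq6}
\int_\Sigma\left(2\langle\nabla_\Sigma\chi,\nabla_\Sigma w\rangle+(2\chi-c)|\nabla_\Sigma w|^2+2\chi^3-3c\chi^2-\frac32\kappa\chi\right)d\sigma\\
-\int_\Sigma\left((\II-cg)(\nabla_\Sigma w,\nabla_\Sigma w)+(H-3c)\chi^2\right)d\sigma.
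\end{multline}
Since $2\chi-c=-tu^2$, the gradient terms in the first integral are
\begin{equation}\label{Pr1Eq7}
-2tu\langle\nabla_\Sigma u,\nabla_\Sigma w\rangle-tu^2|\nabla_\Sigma w|^2=t|\nabla_\Sigma u|^2-t|\nabla_\Sigma u+u\nabla_\Sigma w|^2.
\end{equation}
Since $\kappa+c^2=1$, the remaining terms in that integral are
\begin{equation}\label{Pr1Eq8}
-\frac14(c-z)^2(2c+z)-\frac34\kappa(c-z)=\frac14\left(3z-z^3-2c^3-3\kappa c\right).
\end{equation}
Inserting \eqref{Pr1Eq6}--\eqref{Pr1Eq8} into \eqref{Pr1Eq5} and multiplying by $4$ yields \eqref{Pr1Eq2}.
\end{proof}

From now on, $n=4$, $\kappa=0$ and $c=1$. Then $\cA=|\Sigma|$, and \eqref{Th3Eq1} is exactly \eqref{Th1Eq1} with $q=6$, that is,
\begin{equation}\label{Sec2Eq4}
3\|u\|_6^2\le\int_\Sigma\left(4|\nabla_\Sigma u|^2+3u^2\right)d\mu.
\end{equation}
By density, this holds for Lipschitz functions. Applied to the characteristic function of a component of $\Sigma$, it shows that $\Sigma$ is connected.

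\smallskip
The next lemma describes what happens when the remainder vanishes.

\begin{lemma}\label{Lem1}
Let $\Omega$ be either $M$ or $M$ minus a boundary point, and let $w\in C^\infty(\Omega)$. Assume that $\nabla^2w+2\,dw\otimes dw=|\nabla w|^2g$ in $\Omega$ and $(H-3)\partial_\nu w=0$ on $\Sigma\cap\Omega$. Then there is a constant $\lambda\ge0$ such that $v:=e^{2w}$ satisfies
$$|\nabla v|^2=2\lambda v\quad\text{in }\Omega\qquad\text{and}\qquad\Delta_\Sigma v=3(\lambda-\partial_\nu v)\quad\text{on }\Sigma\cap\Omega.$$
\end{lemma}

\begin{proof}
The first assumption says that $\nabla^2v=\lambda g$, where $\lambda:=|\nabla v|^2/(2v)$. Therefore
$$\nabla\lambda=\frac{\lambda\nabla v}{v}-\frac{|\nabla v|^2\nabla v}{2v^2}=0,$$
and $\lambda$ is constant. By \eqref{Sec2Eq2}, we have $\Delta_\Sigma v=3\lambda-H\partial_\nu v$. The second assumption gives $H\partial_\nu v=3\partial_\nu v$.
\end{proof}

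To pass from \eqref{Sec2Eq4} to the other exponents, we compare the functions
$$\Phi_q(r):=\frac{1}{q-2}\left(\frac2qr^q+1-\frac2q-r^2\right),\qquad r\ge0.$$

\begin{lemma}\label{Lem2}
Let $q\in(1,6)$, $q\ne2$, and $\beta:=(q-1)/5$. Then
$$\Phi_q(r)\le\beta^{-2}\,\Phi_6(1-\beta+\beta r)\quad\text{for all }r\ge0.$$
\end{lemma}

\begin{proof}
Let $D(r)$ be the right-hand side minus the left-hand side. Then $D(1)=D'(1)=D''(1)=0$ and
$$D'''(r)=2(q-1)\left((1-\beta+\beta r)^3-r^{q-3}\right)\quad\text{for }r>0.$$
Hence $D'''$ has the sign of $h(r):=3\ln(1-\beta+\beta r)-(q-3)\ln r$. We have $h(1)=0$ and
$$r(1-\beta+\beta r)h'(r)=(1-\beta)\left((q-1)r-(q-3)\right).$$
It follows that there is $r_1\in[0,1)$ such that $h>0$ on $(0,r_1)\cup(1,\infty)$ and $h<0$ on $(r_1,1)$. Integrating from $r=1$, we get $D\ge0$ on $[r_1,\infty)$ and $D'\le0$ on $(r_1,1]$.

Suppose that $r_1>0$. On $(0,r_1]$, the function $D'$ is convex and $D'(r_1)\le0$, so the set where $D'\le0$ is an interval containing $r_1$. Thus $D\ge\min(D(0),D(r_1))$ on $[0,r_1]$. Writing $x:=1-\beta\in(0,1)$, we have $q=6-5x$ and
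$$D(0)=\frac{(1+x)^2(2+x^2)}{12}-\frac{1}{6-5x}=\frac{14x-2x^2-3x^3-4x^4-5x^5}{12(6-5x)}\ge0.$$
So $D\ge0$ on $[0,r_1]$ as well.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Th1}]
The case $q=6$ is \eqref{Sec2Eq4}. Let $q$ and $\beta$ be as in Lemma~\ref{Lem2}. Replacing $u$ by $\sqrt{u^2+\delta}$ and letting $\delta\to0$, we may assume that $u>0$. For $s\ge0$, put $u_s:=1-\beta+\beta su$. Since $\|u_0\|_6<1$ and $\|u_s\|_6\to\infty$ as $s\to\infty$, we can fix $s>0$ such that $\|u_s\|_6=1$. The function $x\mapsto x^{2/q}/(q-2)$ is concave, both for $q<2$ and for $q>2$, so it lies below its tangent line at $x=1$. Using this fact, then Lemma~\ref{Lem2} and then \eqref{Sec2Eq4}, we obtain
\begin{align*}
\frac{\|su\|_q^2-\|su\|_2^2}{q-2}&\le\int_\Sigma\Phi_q(su)\,d\mu\le\frac{1}{\beta^2}\int_\Sigma\Phi_6(u_s)\,d\mu\\
&=\frac{\|u_s\|_6^2-\|u_s\|_2^2}{4\beta^2}\le\frac{s^2}{3}\int_\Sigma|\nabla_\Sigma u|^2d\mu.
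\end{align*}
This proves \eqref{Th1Eq1} for $q\in(1,6)$, $q\ne2$. The limits $q\to1$ and $q\to2$ give the case $q=1$ and \eqref{Th1Eq2}.

Now assume that a non-constant function $u$ gives equality in \eqref{Sec2Eq4}, and let $t$, $w$ and $\cR$ be given by Proposition~\ref{Pr1}. The proof of Theorem~\ref{Th3} shows that $\cR=0$. Hence Lemma~\ref{Lem1} applies with $\Omega=M$. Moreover, $\nabla_\Sigma u+u\nabla_\Sigma w=0$, so that $u=ke^{-w}$ on $\Sigma$ for some constant $k\ne0$. In particular, $v=e^{2w}$ is not constant on $\Sigma$. By \eqref{Pr1Eq4}, we have $\partial_\nu v=(1-tu^2)v=v-tk^2$. Lemma~\ref{Lem1} then shows that $v-tk^2-\lambda$ is an eigenfunction of $-\Delta_\Sigma$ with eigenvalue $3$. By Theorem~\ref{ThXia}, the manifold is the unit ball.
\end{proof}

The following lemma is a three-dimensional form of the argument of Bakry and Ledoux~\cite{BakLed}. We include a proof, since we need the second assertion for the equality case.

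\begin{lemma}\label{Lem3}
Let $f$ be a $1$-Lipschitz function on $\Sigma$ which vanishes at some point $x_0$. Then $\int_\Sigma\cos f\,d\mu\ge0$. If this integral is zero, then $\int_\Sigma\cos^2f\,d\mu\ge1/4$.
\end{lemma}

\begin{proof}
Put $y:=\cos f$, and for $s>1$ define
$$F(s):=\int_\Sigma\left(\frac{1}{s-y}+\frac{s}{(s-y)^2}\right)d\mu\qquad\text{and}\qquad J(s):=\int_\Sigma\frac{d\mu}{(s-y)^3},$$
so that $F'=-2sJ$. Almost everywhere on $\Sigma$,
$$|\nabla_\Sigma y|^2\le1-y^2=1-s^2+2s(s-y)-(s-y)^2.$$
Applying \eqref{Sec2Eq4} to $(s-y)^{-1/2}$ therefore gives $3J^{1/3}+(s^2-1)J\le2F$. We take $\tau:=\sqrt{s^2-1}$ as the variable and set $a:=\tau F$ and $j:=\tau J^{1/3}$. Then
\begin{equation}\label{Lem3Eq1}
3j+j^3\le2a\qquad\text{and}\qquad\tau\frac{da}{d\tau}=a-2j^3\ge\frac32j\left(1-j^2\right).
\end{equation}

We claim that $a\ge2$ for all $\tau>0$. Suppose that $a(\tau_0)<2$. By \eqref{Lem3Eq1}, we have $j<1$ and $da/d\tau>0$ wherever $a<2$. Hence $a\le a(\tau_0)$ on $(0,\tau_0]$, and $j$ is bounded above on this interval by a constant less than $1$. On the ball $B(x_0,\tau)$ of $\Sigma$, we have $s-y\le(s-1)+f^2/2\le\tau^2$. Thus $j^3\ge\tau^{-3}\mu(B(x_0,\tau))$, which is bounded away from $0$ on $(0,\tau_0]$ because $\Sigma$ is three-dimensional. By \eqref{Lem3Eq1}, the function $\tau\,da/d\tau$ has a positive lower bound on $(0,\tau_0]$. This forces $a\to-\infty$ as $\tau\to0$, whereas $a>0$. The claim follows.

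Let $m_k:=\int_\Sigma y^kd\mu$. As $s\to\infty$, the claim gives
$$0\le F(s)-\frac{2}{\sqrt{s^2-1}}=\frac{3m_1}{s^2}+\frac{4m_2-1}{s^3}+O\left(s^{-4}\right),$$
which implies both assertions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Th2}]
The unit ball gives equality in all three bounds. We prove each bound together with its rigidity statement. Let $d$ be the intrinsic distance of $\Sigma$.

\smallskip
\noindent\emph{The diameter.} Assume that $L:=\diam(\Sigma)\ge\pi$, and choose $x_0,x_1\in\Sigma$ with $d(x_0,x_1)=L$. Set $f:=(\pi/L)\,d(x_0,\cdot)$ and $y:=\cos f$. Lemma~\ref{Lem3} applies to both $f$ and $\pi-f$. Hence $\int_\Sigma y\,d\mu=0$, and then $\int_\Sigma y^2d\mu\ge1/4$. Consequently,
$$\lambda_1(\Sigma)\int_\Sigma y^2d\mu\le\int_\Sigma|\nabla_\Sigma y|^2d\mu\le\frac{\pi^2}{L^2}\int_\Sigma\left(1-y^2\right)d\mu\le\frac{3\pi^2}{L^2}\int_\Sigma y^2d\mu.$$
By Theorem~\ref{ThXia}, it follows that $L=\pi$ and $(M,g)$ is the unit ball.

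\smallskip
\noindent\emph{The area.} Fix $x_0\in\Sigma$ and a function $\varrho\in C^\infty(\Sigma)$ which equals $d(x_0,\cdot)^2$ near $x_0$ and is positive on $\Sigma\setminus\{x_0\}$. For $\varepsilon>0$, let $u_\varepsilon:=\sqrt\varepsilon\,(\varepsilon^2+\varrho)^{-1/2}$. As $\varepsilon\to0$, we have $u_\varepsilon\to0$ in $L^2(\Sigma)$ and in $C^\infty_{\mathrm{loc}}(\Sigma\setminus\{x_0\})$, while
\begin{align*}
\int_\Sigma u_\varepsilon^6\,d\sigma&\longrightarrow\int_{\R^3}\frac{dx}{(1+|x|^2)^3}=\frac{\pi^2}{4},\\
\int_\Sigma|\nabla_\Sigma u_\varepsilon|^2d\sigma&\longrightarrow\int_{\R^3}\frac{|x|^2dx}{(1+|x|^2)^3}=\frac{3\pi^2}{4}.
\end{align*}
Let $t_\varepsilon$, $U_\varepsilon$ and $\cR_\varepsilon$ be associated with $u_\varepsilon$ by Proposition~\ref{Pr1}. Since $\cR_\varepsilon\ge0$, the identity \eqref{Pr1Eq2} shows first that $t_\varepsilon$ stays bounded, and then that
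\begin{equation}\label{Th2Eq1}
0\le4\cR_\varepsilon=\pi^2\left(3t_\varepsilon-\frac{t_\varepsilon^3}{4}\right)-2|\Sigma|+o(1)\le4\pi^2-2|\Sigma|+o(1).
\end{equation}
Therefore $|\Sigma|\le2\pi^2$.

Assume that $|\Sigma|=2\pi^2$. Then $\cR_\varepsilon\to0$ by \eqref{Th2Eq1}. Normalize $U_\varepsilon$ to equal $1$ at a fixed interior point, and set $\Omega:=M\setminus\{x_0\}$. The functions $U_\varepsilon$ are positive and harmonic. They satisfy Robin conditions whose coefficients $1-t_\varepsilon u_\varepsilon^2$ tend to $1$ in $C^\infty_{\mathrm{loc}}(\Sigma\cap\Omega)$. By the Harnack inequality and the Schauder estimates up to the boundary for such problems (see~\cite{Lie}), a subsequence converges in $C^\infty_{\mathrm{loc}}(\Omega)$ to a positive function $U$ with $\partial_\nu U+U=0$ on $\Sigma\cap\Omega$. Since $\cR_\varepsilon\to0$, the function $w:=-\frac12\ln U$ satisfies the assumptions of Lemma~\ref{Lem1}. For $v=1/U$, we thus have
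\begin{equation}\label{Th2Eq2}
|\nabla v|^2=2\lambda v\quad\text{in }\Omega,\qquad\partial_\nu v=v\quad\text{and}\quad\Delta_\Sigma v=3(\lambda-v)\quad\text{on }\Sigma\cap\Omega.
\end{equation}
As $v>0$ in $\Omega$, the first two equations give $\lambda>0$. The first one also shows that $\sqrt v$ has bounded gradient, so $v$ extends to a Lipschitz function on $M$. Now $v$ has no interior critical point and $\partial_\nu v>0$ on $\Sigma\cap\Omega$. Its minimum over $M$ is therefore attained only at $x_0$, and so $v$ is not constant on $\Sigma$. Since a point has zero capacity in $\Sigma$, the last equation of \eqref{Th2Eq2} holds weakly on all of $\Sigma$. Hence $v-\lambda$ is an eigenfunction of $-\Delta_\Sigma$ with eigenvalue $3$, and Theorem~\ref{ThXia} shows that $(M,g)$ is the unit ball.

\smallskip
\noindent\emph{The volume.} Ros' inequality~\cite{Ros} states that if $\Ricci\ge0$ and $H>0$, then $\frac{n}{n-1}\Vol(M)\le\int_\Sigma H^{-1}d\sigma$. As $H\ge3$, we get $\Vol(M)\le|\Sigma|/4\le\pi^2/2$. Equality forces $|\Sigma|=2\pi^2$, which is the case just treated.
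\end{proof}

\end{document}
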